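# Bose Condensate of the Interacting Gas for $D=2$. The Condensate Fraction and the Degeneracy Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ideal Bose gas of $N$ particles in a two-dimensional vessel condenses at temperatures of order $N/\ln N$. We consider the same range of temperatures for a quantum gas with pair repulsion, in the grand canonical ensemble on the unit torus.

For the coupling constant $g=N^{s-1}$, $0\le s<1/8$, and the temperature $T=4\pi tN/\ln N$, we prove that the condensate fraction tends to $q\exp(-st/2q)$ if $q=1-(1-s)t$ is positive, and to zero otherwise. Thus repulsion multiplies the degeneracy temperature by $1/(1-s)$.

The proof passes to a classical field and then bounds the fluctuations of its phase from both sides. The two bounds coincide, which forces the phase to be Gaussian. The Appendix contains the infrared bound for nonlinear observables used in this argument.

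---

Einstein's argument for condensation compares the number of particles with the number that the excited levels can hold. For $D=2$ the latter grows logarithmically with the size of the vessel, so no condensate survives in the thermodynamic limit. Maslov [1] stressed that a condensate is nevertheless present at finite $N$. He related it to the Erdős–Lehner problem on partitions [2] and obtained a degeneracy temperature of order $N/\ln N$ for noninteracting particles. On the unit torus, with the one-particle energy $p^2$, the condensate fraction at $T=4\pi tN/\ln N$ tends to $(1-t)_+$. The rigorous theory of the ideal gas, including fluctuations, is given in [3].

For a repulsive gas, physicists have a different picture, due to Popov [4] and developed in [5–7]. Short waves behave as in the ideal gas. Long waves form a quasicondensate, which has a fixed modulus and a fluctuating phase.

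Rigorous results are less complete. For $D=3$, condensation at positive temperature was proved in the Gross–Pitaevskii limit in [8], and the preprint [9] treats dilute hard spheres in the thermodynamic limit. For $D=2$, condensation is known for low-energy states in the Gross–Pitaevskii limit [10], and the free energy at positive temperature was studied in [11, 12]. The papers [13–16] derive a classical field from the two-dimensional quantum gas in a window where the lowest level holds $O(T)=o(N)$ particles. For the classical XY model there are power-law bounds on correlations [17, 18] and a Gaussian limit for the gradient field [19]. We know of no published result that determines the condensate fraction of an interacting two-dimensional gas at $T\asymp N/\ln N$.

In this paper we determine it. Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. Let $v\in C_c^\infty(\mathbb R^2)$ be even, with $v\ge0$, $\hat v\ge0$ and $\int v=1$, and let $v_R$ be the periodization of $R^{-2}v(x/R)$. On the bosonic Fock space consider

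$$H=-\sum_i\Delta_i+g\sum_{i<j}v_R(x_i-x_j).\tag{1}$$

The Gibbs state is proportional to $e^{-\beta(H-\mu\mathcal N)}$, where $\beta=1/T$ and $\mathcal N$ is the number of particles. As $N\to\infty$, we assume that

$$\frac{T\ln N}{4\pi N}\to t>0,\qquad \liminf Ng>0,\qquad \frac{\ln (Ng)}{\ln N}\to s,\qquad R=N^{-\alpha}.\tag{2}$$

Let $m=\sqrt{1+Ng}$ be the inverse healing length. For $0\le\tau\le1$, let $\mathcal N_\tau$ be the number of particles with momenta $|p|\le m^{1-\tau}$. Since $p\in2\pi\mathbb Z^2$, the operator $\mathcal N_1$ counts the particles in the condensate $p=0$.

**Theorem.** *Let $0\le s<1/8$ and $3s<\alpha<1/2-s$. Choose $\mu$ so that $\langle\mathcal N\rangle=N$, and set $q=1-(1-s)t$. Then, for every $\tau\in[0,1]$,*

$$\lim_{N\to\infty}\frac{\langle\mathcal N_\tau\rangle}{N}=\begin{cases}q\exp\left(-\dfrac{\tau st}{2q}\right),&q>0,\\[2mm]0,&q\le0.\end{cases}\tag{3}$$

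In particular, the degeneracy temperature is

$$T_d\sim\frac{4\pi N}{(1-s)\ln N}\sim\frac{4\pi N}{\ln(1/g)}.\tag{4}$$

For $s=0$, formula (3) extends the ideal-gas law to the interacting gas, including couplings for which $Ng\to\infty$ more slowly than any power. For $s>0$ and $1\le t<1/(1-s)$, the repulsive gas has a condensate while the ideal gas has none. Formula (3) is the one that Popov's picture suggests: $q$ is the quasicondensate fraction, and $st/2q$ is the variance of its phase.

The restriction $s<1/8$ is used only in Lemma 1. We expect (3) to hold for all $s<1$ and in the canonical ensemble, but we do not prove this.

**The lattice field.** Throughout,

$$L=\ln N,\qquad\varkappa=1/L,\qquad\lambda=gT,\qquad M=mL.$$

Thus $\lambda=N^{s+o(1)}$ and $\lambda L\asymp m^2\ge1$. The letters $c,C$ denote positive constants independent of $N$.

Let $a=1/(2N^4)$. On the lattice $(a\mathbb Z/\mathbb Z)^2$ we write $\int$ for $a^2\sum$, and $\nabla,\Delta$ for the difference operators. The symbol of $-\Delta$ is $\omega(p)=\omega_1(p_1)+\omega_1(p_2)$, where $\omega_1(k)=4a^{-2}\sin^2(ak/2)$. On the Brillouin zone, $cp^2\le\omega(p)\le p^2$.

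For $|r|\le CL$, let $\nu$ be the probability measure on complex fields with density proportional to $e^{-S}$, where

$$S=\int\bigl(|\nabla\phi|^2+\varkappa|\phi|^2\bigr)+V_a,\qquad V_a=\frac\lambda2\int(|\phi|^2-r)^2.\tag{5}$$

Let $\mathbb P$ be the Gaussian measure obtained by omitting $V_a$. For functions of $\phi$, the brackets $\langle\cdot\rangle$ denote the mean with respect to $\nu$, and $\|\cdot\|_j$ is the norm in $L^j(\nu)$. The spatial $L^2$ norm is $|\cdot|_2$. For a stationary random field $F$ we put $G_F(p)=\langle|\hat F(p)|^2\rangle$, so that $\sum_pG_F(p)=\|F(x)\|_2^2$.

We use the Gaussian domination theorem of Fröhlich, Simon and Spencer [20]: for every complex function $f$ on the bonds,

$$\Bigl\langle\exp\Bigl(2\operatorname{Re}\int\bar f\,\nabla\phi\Bigr)\Bigr\rangle\le\exp\int|f|^2.\tag{6}$$

So the Laplace transform of the nonzero modes is bounded by that of the Gaussian field with variances $1/\omega(p)$. In particular, $G_\phi(p)\le1/\omega(p)$ for $p\ne0$.

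Since $\mathbb EV_a\le C\lambda L^2$, Jensen's inequality gives $d\nu/d\mathbb P\le\exp(C\lambda L^2-V_a)$. Moreover, $V_a\ge\frac\lambda2(|\phi|_2^2-r)^2$. Writing $\mathcal H$ for the relative entropy, we obtain

$$\mathcal H(\nu|\mathbb P)\le Cm^2L,\qquad \nu(|\phi|_2^2>y)\le e^{-cy}\quad\text{for }y\ge CL.\tag{7}$$

By (6) and (7), every Fourier multiplier $b$ satisfies

$$\|(b\phi)(x)\|_j\le C_j\Bigl(L|b(0)|^2+\sum_{p\ne0}\frac{|b(p)|^2}{p^2}\Bigr)^{1/2}\le C_j\sqrt L\,\sup|b|.\tag{8}$$

**Transition from the quantum gas to the classical field.** Put $e_p=p^2+\varkappa$ and

$$n(p)=\frac{\beta}{e^{\beta e_p}-1},\qquad n_a(p)=\frac1{\omega(p)+\varkappa},$$

with $n_a=0$ outside the Brillouin zone. Let $\bar n$ and $\bar n_a$ be the sums of these quantities over $p$. Let $\check n(x)=\sum n(p)e^{ipx}$ and $\gamma=\int v_R\check n$. The numbers $\bar n,\bar n_a,\gamma$ are $O(L)$. We set

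$$\rho=\frac{\mu+\varkappa}{\lambda},\qquad r=\rho+2\bar n_a-\bar n-\gamma,\qquad Q_\tau=\sum_{|p|\le m^{1-\tau}}|\hat\phi(p)|^2 .$$

**Lemma 1.** *If $|\mu|\le Cm^2$, then*

$$\beta\langle\mathcal N\rangle=\langle|\phi|_2^2\rangle+\bar n-\bar n_a+o(1),\qquad\beta\langle\mathcal N_\tau\rangle=\langle Q_\tau\rangle+o(1).\tag{9}$$

Coherent states are a standard tool for such limits; see [13, 16]. Here $\lambda$ grows as a power of $N$, and the partition function must be found with a small relative error.

*Proof.* Take independent standard complex Gaussian variables $\xi_p$. Realize $\mathbb P$ by $\phi=\sum\sqrt{n_a(p)}\,\xi_pe^{ipx}$, and define $\psi=\sum\sqrt{n(p)}\,\xi_pe^{ipx}$ on $\mathbb T$. For a measure $\pi$ on $\mathbb T$ put

$$V(\pi)=\frac\lambda2\iint v_R(x-y)\,(\pi-\rho)(dx)\,(\pi-\rho)(dy).$$

This functional is convex and nonnegative. Write $V=V(|\psi|^2)$. We have $|\rho|\le CL$ and $\mathbb EV\le C\lambda L^2$.

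*Comparison of $V$ with $V_a$.* Let $\epsilon_p=\min(1,R(1+|p|))$. Since $\beta\le R^2$, we have $|\sqrt{n(p)}-\sqrt{n_a(p)}|\le C\epsilon_pe_p^{-1/2}$. Expand $V$ and $V_a$ in Wick polynomials. The parts of degree two are

$$\lambda\sum_p\bigl(\widehat{v_R\check n}(p)+\bar n-\rho\bigr)n(p)(|\xi_p|^2-1),\qquad \lambda(2\bar n_a-r)\sum_pn_a(p)(|\xi_p|^2-1).$$

We have $|\widehat{v_R\check n}(p)-\gamma|\le CL\epsilon_p$. By the choice of $r$, the difference of these parts has variance at most $\lambda^2R^2L^C$.

The parts of degree four are sums over $p_1-p_2+p_3-p_4=0$. Their coefficients are $\frac\lambda2\hat v(R(p_1-p_2))\prod\sqrt{n(p_i)}$ and $\frac\lambda2\prod\sqrt{n_a(p_i)}$, which differ by at most $C\lambda\max\epsilon_{p_i}\prod e_{p_i}^{-1/2}$. If the largest momentum is of order $P$, then so is the second largest. Such quadruples therefore contribute at most

$$C\lambda^2\min(1,RP)^2P^{-2}(L+\ln P)^2$$

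to the variance. Summing over dyadic $P$ and adding the zero quadruple, we again obtain $\lambda^2R^2L^C$. On the lattice there are also terms in which momentum is conserved only modulo $2\pi/a$. They contain a momentum of order $1/a$ and contribute at most $C\lambda^2a^2L^3$. Similarly, $|\psi|_2^2-|\phi|_2^2$ has variance at most $R^2L^C$.

A Gaussian polynomial of degree at most four exceeds $y$ times its $L^2$ norm with probability at most $Ce^{-c\sqrt y}$ [21, Theorem 6.7]. Fix a small $\delta>0$ with $\alpha>3s+3\delta$. Outside an event of probability at most $\exp(-N^{s+\delta/2})$, we then have

$$\begin{gathered}|V-\mathbb EV-V_a+\mathbb EV_a|\le N^{-\delta},\qquad \bigl||\psi|_2^2-\bar n-|\phi|_2^2+\bar n_a\bigr|\le N^{-\delta},\\ \sup|\psi|^2\le N^{s+\delta}.\end{gathered}\tag{10}$$

The last bound is Gaussian concentration for the supremum, since $\bar n=O(L)$ and $\mathbb E\sup|\psi|=N^{o(1)}$.

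*Bounds for the partition function.* For $|\zeta|\le\varkappa/4$ put

$$\Xi(\zeta)=\operatorname{tr}e^{-\beta(H-\mu\mathcal N-\zeta\mathcal N_\tau)},\qquad \Xi_0=\operatorname{tr}e^{-\beta\,d\Gamma(-\Delta+\varkappa)}.$$

For one mode, in terms of coherent states,

$$e^{-xa^*a}=e^x\int e^{-(e^x-1)|z|^2}|z\rangle\langle z|\,\frac{d^2z}{\pi}.$$

Hence

$$e^{-\beta(d\Gamma(-\Delta+\varkappa)-\zeta\mathcal N_\tau)}=\Xi_0\,\mathbb E\bigl[w_\zeta\,|\sqrt T\psi\rangle\langle\sqrt T\psi|\bigr],$$

where

$$\ln w_\zeta=\sum_{|p|\le m^{1-\tau}}\Bigl(Te^{\beta e_p}(1-e^{-\beta\zeta})|\hat\psi(p)|^2-\beta\zeta\Bigr)=\zeta Q_\tau(1+O(\beta m^2))+O(\beta m^2).$$

In particular, $\mathbb Ew_\zeta^2\le C$ and $\mathbb E\ln w_\zeta\ge-C$.

The remaining part of the exponent is the operator of multiplication by

$$W=V(\beta\pi_{\mathbf x})-\epsilon\beta|\mathbf x|-\tfrac12\lambda\rho^2,\qquad\epsilon=\tfrac12\lambda\beta v_R(0)=N^{s+2\alpha-1+o(1)}.$$

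Here $\mathbf x$ is a configuration of $|\mathbf x|$ particles and $\pi_{\mathbf x}$ is its counting measure. In the coherent state $\sqrt T\psi$, the configuration is a Poisson process with intensity $T|\psi|^2$, and the mean of $W$ is $V-\frac12\lambda\rho^2$. Denoting the Poisson mean by $\mathbb E_{\mathbf x}$, we have

$$\mathbb E[w_\zeta e^{-V}]\le\frac{\Xi(\zeta)}{\Xi_0}e^{-\lambda\rho^2/2}\le\mathbb E\bigl[w_\zeta\,\mathbb E_{\mathbf x}e^{-V(\beta\pi_{\mathbf x})+\epsilon\beta|\mathbf x|}\bigr].\tag{11}$$

The right-hand inequality is the Golden–Thompson inequality. For the left-hand one, apply the Gibbs variational principle to the mixture of coherent states with weight proportional to $w_\zeta e^{-V}d\mathbb P$. By monotonicity, its quantum entropy relative to the free state does not exceed the relative entropy of the two mixing measures.

Put $f=\lambda v_R*(|\psi|^2-\rho)$. Convexity gives $V(\beta\pi_{\mathbf x})\ge V+\int f\,(\beta\pi_{\mathbf x}-|\psi|^2)$. When (10) holds, the exponential formula for a Poisson process therefore bounds the inner mean in (11) by

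$$e^{-V}\exp\int|\psi|^2\bigl(\epsilon+\beta(f-\epsilon)^2\bigr)\le e^{-V}(1+O(N^{-\delta})).$$

Here we used $2s+2\alpha<1$ and $5s<1$, with $\delta$ small enough. When (10) fails, the inner mean is still bounded by a constant, because $V(\beta\pi_{\mathbf x})\ge\frac\lambda2(\beta|\mathbf x|-\rho)^2$.

The left side of (11) is at least $\exp(-C\lambda L^2)=\exp(-N^{s+o(1)})$. By the Cauchy–Schwarz inequality, the exceptional event is thus negligible. It is negligible for the same reason when $V$ is replaced by $V_a$. Using (10), we conclude that

$$\ln\Xi(\zeta)-\ln\Xi(0)=\ln\langle e^{\zeta Q_\tau}\rangle+O(N^{-\delta})=\zeta\langle Q_\tau\rangle+O(\zeta^2L^2+N^{-\delta}).$$

The last equality follows from (7). Since $\ln\Xi$ is convex, the choice $\zeta=\pm N^{-\delta/2}$ gives the second relation in (9).

For the first relation, use (11) with $w_0=1$ and with $\mu+\zeta$ in place of $\mu$. This change multiplies $e^{\lambda\rho^2/2-V}$ by $e^{\zeta|\psi|_2^2}$. The same argument then applies with $|\phi|_2^2+\bar n-\bar n_a$ in place of $Q_\tau$. ∎

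**The density of the quasicondensate.** Let $\phi_m$ be the part of $\phi$ with $|p|\le m$, and put

$$n_m=\sum_{|p|>m}n_a(p),\qquad K=r-2n_m,\qquad K_+=\max(K,0).$$

**Lemma 2.** *We have*

$$\bigl\||\phi_m(x)|^2-K_+\bigr\|_2=o(L),\qquad\langle|\phi|_2^2\rangle=K_++n_m+o(L).\tag{12}$$

*Proof.* By Talagrand's transport inequality [22] and (7), the field $\phi$ with law $\nu$ can be coupled to a field $\phi^0$ with law $\mathbb P$ so that

$$\mathbb E|\nabla(\phi-\phi^0)|_2^2\le\mathcal H(\nu|\mathbb P)\le Cm^2L.$$

Let $\phi^0_>$ be the part of $\phi^0$ with $|p|>M$. Estimating the modes $m<|p|\le M$ by (8), we get $\mathbb E|\phi-\phi_m-\phi_>^0|_2^2=O(\ln L)$. The pointwise $L^j$ norms of all these fields are $O(\sqrt L)$. We may therefore replace $\phi$ by $\phi_m+\phi_>^0$ in $\int|\phi|^2$ and in $\int(|\phi|^2-r)^2$, with mean errors $o(L)$ and $o(L^2)$, respectively.

Expand in monomials of degree $k\ge1$ in $\phi^0_>$ and its conjugate. Their coefficients contain only momenta $|p|\le3m$. The covariance of such a monomial is a polynomial, without constant term, in the covariance $C_>(x)$ of $\phi_>^0$. Its linear term has no modes below $M$. The other terms have Fourier coefficients at most $CL^{k-2}\int C_>^2\le CL^{k-2}M^{-2}$. Hence the part of the centered monomial with $|p|\le3m$ has variance $O(L^{k-4})$, and each monomial may be replaced by its mean. Since $C_>(0)=n_m+O(\ln L)$, we obtain

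$$\begin{aligned}\langle|\phi|_2^2\rangle&=\langle|\phi_m|^2\rangle+n_m+o(L),\\ \frac2\lambda\langle V_a\rangle&=\langle(|\phi_m|^2-K)^2\rangle+2n_m(r-n_m)+o(L^2).\end{aligned}\tag{13}$$

Let $\nu'$ be the Gaussian measure with mean $\sqrt{K_+}$ and mode variances $1/(\omega(p)+m^2)$. The sum of these variances is $n_m+O(1)$, so

$$\frac2\lambda\mathbb E_{\nu'}V_a=(K_+-K)^2+2n_m(r-n_m)+O(L).$$

With $x_p=(\omega(p)+\varkappa)/(\omega(p)+m^2)$, we also have

$$\mathcal H(\nu'|\mathbb P)=\varkappa K_++\sum_p(x_p-1-\ln x_p)=O(m^2+\ln L)=o(\lambda L^2).$$

The variational principle gives $\langle V_a\rangle\le\mathbb E_{\nu'}V_a+\mathcal H(\nu'|\mathbb P)$. Since $(y-K)^2\ge(y-K_+)^2+(K_+-K)^2$ for $y\ge0$, relations (13) yield (12). ∎

**The stiffness of the phase.** In this and the next section we assume that $K/L\to\kappa>0$.

Lower bounds on phase fluctuations are usually obtained by rotating the field through a slowly varying angle, as in [17]. A plain rotation also moves the short waves, and it gives the total density in place of $K$. We therefore add a correction.

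For a real function $h$ with momenta $|k|\le m$, set

$$\mathsf G=(-\Delta+M^2)^{-1},\qquad\mathsf D=[\Delta,h],\qquad\mathsf B=\tfrac i2\mathsf G\mathsf D.$$

Let $X_h$ be the derivative along the vector field $ih\phi+\mathsf B\phi$, and let $Y_h=X_hS$.

**Lemma 3.** *For smooth functions $F$ of polynomial growth, and uniformly in $h$,*

$$\langle X_hF\rangle=\langle Y_hF\rangle,\qquad\|Y_h\|_2^2\le(2K+o(L))\,|\nabla h|_2^2,\tag{14}$$

$$\|(\mathsf B\phi)(x)\|_j\le\frac{C_j\sqrt L}{M}\sum_k|k|\,|\hat h(k)|.\tag{15}$$

*Proof.* We have $ih+\mathsf B=\frac i2\mathsf G(\mathsf G^{-1}h+h\mathsf G^{-1})$, and the operator in parentheses is self-adjoint. So the vector field has zero divergence and preserves the form $(\phi,\mathsf G^{-1}\phi)$. Zero divergence gives the first identity in (14).

The operator $[\Delta,e^{ikx}]$ sends $e^{ipx}$ to $(\omega(p)-\omega(p+k))e^{i(p+k)x}$, and $|\omega(p+k)-\omega(p)|\le C|k|(|p|+|k|)$. Hence $\mathsf G[\Delta,e^{ikx}]$ is the product of $e^{ikx}$ and a multiplier bounded by $C|k|/M$. Now (8) gives (15).

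By translation invariance, it suffices to prove the inequality in (14) for $h=\cos kx$. Write

$$S=(\phi,\mathsf G^{-1}\phi)+U,\qquad U=\int u(|\phi|^2)-M^2|\phi|_2^2,\qquad u(y)=\tfrac\lambda2(y-r)^2+\varkappa y.$$

The function $U$ is invariant under local rotations. Therefore $Y_h=U'(\mathsf B\phi)$ and

$$\|Y_h\|_2^2=\langle X_hY_h\rangle=\bigl\langle U'\bigl(([\mathsf B,ih]+\mathsf B^2)\phi\bigr)+U''(\mathsf B\phi,\mathsf B\phi)\bigr\rangle.$$

Put $\mathsf E=[\mathsf D,h]$, so that $\mathsf E_{xy}=\Delta_{xy}(h(y)-h(x))^2$. Since $[\mathsf G,h]=\mathsf G\mathsf D\mathsf G$,

$$[\mathsf B,ih]+\mathsf B^2=-\tfrac12\mathsf G\mathsf E-\tfrac34\mathsf G\mathsf D\mathsf G\mathsf D.$$

This operator is a bounded number of exponentials times multipliers of size $O(k^2/M^2)$. By (8), (15) and Hölder's inequality, the term $\int u$ contributes $O(\lambda L^2k^2/M^2)=O(k^2/L)$.

The term $-M^2|\phi|_2^2$ contributes the mean of

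$$M^2\operatorname{Re}(\phi,\mathsf G\mathsf E\phi)+\tfrac32M^2\operatorname{Re}(\phi,\mathsf G\mathsf D\mathsf G\mathsf D\phi)-\tfrac12M^2|\mathsf G\mathsf D\phi|_2^2.$$

The means of the last two terms are bounded by

$$Ck^2\sum_pG_\phi(p)\frac{M^2(p^2+k^2)}{(p^2+M^2)^2}=O(k^2).$$

The diagonal entries of $\mathsf E$ in the Fourier basis are at most $2|\nabla h|_2^2$. Finally, by (6) and Lemma 2,

$$\sum_pG_\phi(p)\frac{M^2}{\omega(p)+M^2}\le\langle|\phi_m|^2\rangle+O(\ln L)=K+o(L).$$

This proves (14). ∎

**The two-dimensional Bose condensate.** For $1\le P\le m$, let $\mathsf S_P$ be the multiplier $\prod_{i=1,2}(1-|p_i|/P)_+$. It is the convolution with a Fejér kernel $s_P$, which satisfies

$$0\le s_P\le CP^2,\qquad\int s_P=1,\qquad\int s_P(y)|e^{ipy}-1|^2\le\frac{C|p|}P.\tag{16}$$

For every function $f$ and every point $x$,

$$\int s_P(y-x)\,|f(y)-\mathsf S_Pf(x)|^2\le C|\nabla f|_2^2.\tag{17}$$

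Indeed, for the modes $|p|>P$ this follows from $s_P\le CP^2$. For the other modes, replace $\mathsf S_Pf(x)$ by $f(x)$ and use the Cauchy–Schwarz inequality, (16), and $\sum_{0<|p|\le P}|p|^{-1}\le CP$.

Define

$$Z_\tau=\frac{\mathsf S_{m^{1-\tau}}\phi}{\sqrt K},\qquad\eta=\lim\frac{\ln m}{4\pi K}=\frac s{8\pi\kappa}.$$

By (8), the moments of $Z_\tau$ are bounded, and for $\tau'\le\tau$ we have

$$\|Z_\tau-Z_{\tau'}\|_j^2\le C_j\frac{1+(\tau-\tau')\ln m}K,\qquad\|Z_\tau-\mathsf S_{m^{1-\tau}}Z_{\tau'}\|_2^2\le\frac CK.\tag{18}$$

**Lemma 4.** *For every $\tau\in[0,1]$, we have $|Z_\tau(x)|^2\to e^{-\eta\tau}$ in $L^1(\nu)$.*

*Proof.* The case $\tau=0$ follows from Lemma 2 and (8). If $s=0$, then (18) completes the proof.

Let $s>0$, and suppose that the assertion holds on $[0,\tau_0]$. We extend it to $\tau_1=\min(\tau_0+\delta_0,1)$, where $\delta_0>0$ does not depend on $\tau_0$. Finitely many such extensions prove the lemma.

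*Step 1. The averaged field does not vanish.* Put $b=\frac12e^{-\eta/2}$. For $\tau\in[\tau_0,\tau_1]$ and $P=m^{1-\tau}$, consider

$$F=\mathsf S_P|Z_{\tau_0}|^2(0)-|\mathsf S_PZ_{\tau_0}(0)|^2.$$

This is a nonnegative quadratic form in the nonzero modes of $\phi$. By (17), $F\le C|\nabla\phi|_2^2/K$. Its mean for the dominating Gaussian field is at most $C\delta_0+o(1)$.

The exponential of such a form is a Gaussian average of exponentials of linear forms. So (6) gives $\langle e^{cKF}\rangle\le\exp(2cK(C\delta_0+o(1)))$ for small $c$, and hence $\nu(F>3C\delta_0)\to0$. Choose $\delta_0$ so that $3C\delta_0<e^{-\eta}/2$. The induction hypothesis and (18) now give

$$\nu(b\le|Z_\tau(x)|\le2)\to1\qquad\text{for every }\tau\le\tau_1.\tag{19}$$

*Step 2. Definition of the phase.* Fix a large integer $J$ and put $\varepsilon=J^{-1/2}$. In the rest of the proof, the constants in $O(\cdot)$ do not depend on $J$, whereas $o(1)$ refers to $N\to\infty$ with $J$ fixed. Let

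$$U_j=Z_{j\tau_1/J},\qquad P_j=m^{1-j\tau_1/J},\qquad0\le j\le J.$$

Choose a real $\varphi\in C_c^\infty(\mathbb C^2)$ equal to the principal value of $\arg(z/z')$ in a neighborhood of the set

$$\mathcal D=\{b\le|z|,|z'|\le2,\ |z-z'|\le b/2\}.$$

Define

$$\Phi(z_0,\dots,z_J)=\sum_{j<J}\varphi(z_j,z_{j+1}),\qquad\theta(x)=\Phi(U_0(x),\dots,U_J(x)).$$

Call a point $x$ regular if all the pairs $(U_j(x),U_{j+1}(x))$ lie in $\mathcal D$. By (19) and the eighth moment in (18), a given point is irregular with probability $O(J^{-3})+o(1)$.

Write $\nabla_j\Phi\in\mathbb C$ for the gradient in $z_j$. Everywhere $(1+|z_j|)|\nabla_j\Phi|\le C$. At a regular point,

$$e^{i\theta}=\frac{U_0/|U_0|}{U_J/|U_J|},\qquad\nabla_0\Phi=\chi(U_0),\qquad\nabla_J\Phi=-\chi(U_J),\qquad\nabla_j\Phi=0\quad(0<j<J).\tag{20}$$

Here $\chi$ is a bounded Lipschitz function equal to $iz/|z|^2$ near the annulus $b\le|z|\le2$. Using (20) at all points thus causes a total $L^2$ error $J\cdot O(J^{-3/2})+o(1)=O(\varepsilon)+o(1)$.

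*Step 3. Upper bound for the fluctuations.* Define $U_j'$ and $\theta'$ in the same way, but smoothing only in the variable $x_2$. Define $\theta''$ by smoothing only in $x_1$. By (8),

$$\|U_j-U_j'\|_2^2\le\frac CK\sum_{|p_2|\le P_j}\sum_{p_1\ne0}\frac{\min(1,|p_1|/P_j)^2}{p_1^2}\le\frac CK.$$

Hence $\theta'-\theta$ and $\theta''-\theta$ tend to zero in $L^2(\nu)$. Also, the formulas for the gradients in (20) hold for $U_j'$, with the same total error.

Apply Lemma 5 of the Appendix to $\theta'$, and let $\Gamma(p_2)$ be the quantity defined there. The term $j=0$ contributes at most $\|\chi(U_0')\|_2=1+o(1)$ to $\Gamma$. The term $j=J$ is always bounded. It is $o(1)$ if $|p_2|\ge LP_J$, because then only the frequencies of $\chi(U_J')$ exceeding $|p_2|/2$ enter, while $\|\nabla_2\chi(U_J')\|_2\le CP_J$. For $0<|p_1|\le N$ we obtain

$$\omega_1(p_1)G_{\theta'}(p)\le\begin{cases}C/K&\text{always},\\[1mm]\Lambda:=\dfrac{1+O(\varepsilon)+o(1)}{2K}&\text{if }|p_2|\ge LP_J.\end{cases}\tag{21}$$

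The same holds for $\theta''$ with the coordinates interchanged.

Fix $0<\tau<\tau_1$, and put

$$P=m^{1-\tau},\qquad\mathcal B=\{PL^{-1/2}\le|p|\le m\}.$$

The ratio $P/P_J$ grows as a power of $N$. We estimate the sum of $G_{\theta'}$ over the part of $\mathcal B$ where $|p_1|\le|p_2|$.

In the cone $|p_1|<\varepsilon|p_2|$, use $G_{\theta'}\le2G_{\theta''}+2G_{\theta'-\theta''}$ and the first bound in (21) for $\theta''$. This cone contributes $O(\varepsilon)+o(1)$.

Outside the cone, put $\Sigma(p_2)=\sum_kG_{\theta'-\theta''}(k,p_2)$. There is a momentum $k\in[\varepsilon|p_2|/2,\varepsilon|p_2|]$ with $G_{\theta'-\theta''}(k,p_2)\le C\Sigma(p_2)/(\varepsilon|p_2|)$. The second bound in (21) for $\theta''$ gives

$$G_{\theta'}(k,p_2)\le\frac{(1+\varepsilon)\Lambda}{\omega_1(p_2)}+\frac{C\Sigma(p_2)}{\varepsilon^2|p_2|}.$$

By Lemma 5, $1/G_{\theta'}$ is a concave function of $\omega_1(p_1)$. Interpolate between $k$ and the largest momentum not exceeding $N$, where (21) applies. This yields

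$$\frac1{G_{\theta'}(p)}\ge\frac{1-o(1)}{G_{\theta'}(k,p_2)}+\frac{\omega_1(p_1)-\omega_1(k)}\Lambda.$$

For $y\ge0$, the map $x\mapsto(x^{-1}+y)^{-1}$ is increasing and 1-Lipschitz. Therefore

$$G_{\theta'}(p)\le\frac{1+O(\varepsilon)+o(1)}{2Kp^2}+\frac{C\Sigma(p_2)}{\varepsilon^2|p_2|}.$$

The last term sums to at most $C\varepsilon^{-2}\|\theta'-\theta''\|_2^2=o(1)$.

The other half of $\mathcal B$ is treated in the same way using $\theta''$. Since $\sum_{\mathcal B}(2Kp^2)^{-1}\to\eta\tau$, we get $\sum_{\mathcal B}G_\theta\le\eta\tau+O(\varepsilon)+o(1)$.

Now put $P'=PL^{-1/4}$ and $\vartheta=\theta-\mathsf S_{P'}\theta$. The modes below $\mathcal B$ contribute $o(1)$ to $\|\vartheta\|_2^2$, because $\theta$ is bounded and the multiplier $1-\mathsf S_{P'}$ is $O(L^{-1/4})$ there. The modes above $\mathcal B$ contribute at most

$$Cm^{-2}\|\nabla\theta\|_2^2\le C_Jm^{-2}\sum_j\|\nabla U_j\|_2^2\le C_J/K.$$

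Thus

$$\|\vartheta\|_2^2\le\eta\tau+O(\varepsilon)+o(1).\tag{22}$$

*Step 4. The phase is Gaussian.* Take

$$h(x)=\sum_{k\in\mathcal B}\frac{e^{ikx}}{2Kk^2}.$$

Then

$$|h|\le h(0)=\eta\tau+o(1),\qquad2K|\nabla h|_2^2\le h(0),\qquad|h|_2\le\frac{C\sqrt L}{KP}.\tag{23}$$

By (8) and (17), $\mathsf S_{P_j}(h\phi)/\sqrt K$ differs from $(\mathsf S_{P_j}h)U_j$ by $O(|\nabla h|_2)=o(1)$ in $L^2(\nu)$. By (15), $\|\mathsf B\phi\|_2=o(1)$. Hence, uniformly in the point,

$$X_hU_j=i(\mathsf S_{P_j}h)\,U_j+o(1).$$

Since $\mathsf S_{P_J}h=0$, relation (20) shows that $X_h\theta=\mathsf S_mh$ up to an $L^2$ error $O(\varepsilon)+o(1)$. Moreover, $\sup|(1-\mathsf S_{P'})\mathsf S_mh-h|=O(\ln L/K)$. Therefore

$$\sup_y\|X_h\vartheta(y)-h(y)\|_2=O(\varepsilon)+o(1).\tag{24}$$

Combining (14) with (22)–(24), we find

$$\|\vartheta(0)-Y_h\|_2^2=\|\vartheta\|_2^2-2\langle X_h\vartheta(0)\rangle+\|Y_h\|_2^2=O(\varepsilon)+o(1).\tag{25}$$

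This is near equality in the Cramér–Rao inequality, and Stein's argument turns it into a Gaussian law. Consider either of the two choices

$$\begin{aligned}F&=\vartheta(y),&\tilde h&=h(\cdot-y),&\sigma^2&=h(0);\\ F&=\vartheta(y)-\vartheta(y'),&\tilde h&=h(\cdot-y)-h(\cdot-y'),&\sigma^2&=2h(0)-2h(y-y').\end{aligned}$$

By (14), (24), (25) and translation invariance, for $0\le z\le1$,

$$\frac d{dz}\langle e^{izF}\rangle=i\langle Y_{\tilde h}e^{izF}\rangle+O(\sqrt\varepsilon)+o(1)=-z\sigma^2\langle e^{izF}\rangle+O(\sqrt\varepsilon)+o(1).$$

So $\langle e^{iF}\rangle=e^{-\sigma^2/2}+O(\sqrt\varepsilon)+o(1)$, uniformly in $y,y'$.

Let $A=\mathsf S_Pe^{i\vartheta}(0)$. By (16) and (23), $\iint s_P(y)s_P(y')|h(y-y')|\le CP|h|_2\to0$. The two choices of $F$ give $\langle A\rangle$ and $\langle|A|^2\rangle$, and we obtain

$$\|A-e^{-\eta\tau/2}\|_2^2=O(\sqrt\varepsilon)+o(1).\tag{26}$$

It remains to compare $|A|$ with $|Z_\tau(0)|$. By (18), $Z_\tau=\mathsf S_PU_0+o(1)$. Since $|U_0|\to1$, relation (20) gives

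$$U_0=e^{i\vartheta}\,e^{i\mathsf S_{P'}\theta}\,e(U_J)$$

up to an $L^2$ error $O(\varepsilon)+o(1)$. Here $e(z)$ is a bounded Lipschitz function equal to $z/|z|$ on the annulus.

Each of the fields $F=\mathsf S_{P'}\theta$ and $F=U_J$ has momenta $O(P')$. By (16),

$$\int s_P(y)\|F(y)-F(0)\|_2^2\le C\frac{P'}{P}\|F\|_2^2\to0.$$

So the last two factors in the expression for $U_0$ can be taken outside the average $\mathsf S_P$, and $\bigl\||Z_\tau(0)|-|A|\bigr\|_2=O(\varepsilon)+o(1)$.

In (26), let $N\to\infty$ and then $J\to\infty$. This proves the assertion for $\tau<\tau_1$. For $\tau=\tau_1$ it follows from (18). ∎

**The degeneracy temperature.** We now prove the theorem. Note that $K=\mu/\lambda+O(L)$, where the last term does not depend on $\mu$. So Lemmas 1 and 2 apply whenever $|K|\le CL$. Further,

$$\bar n-\bar n_a+n_m=\sum_{|p|>m}n(p)+o(1)=\frac1{4\pi}\ln\frac T{m^2}+O(1)=\frac{1-s}{4\pi}L+o(L).$$

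Therefore (9) and (12) give

$$\beta\langle\mathcal N\rangle=K_++\frac{1-s}{4\pi}L+o(L).\tag{27}$$

The left side increases with $\mu$, and $\beta N/L\to1/(4\pi t)$.

If $q>0$, it follows that $\langle\mathcal N\rangle=N$ forces $K/L\to q/(4\pi t)$. Hence $TK/N\to q$ and $\eta=st/2q$. By (6), $\langle Q_\tau\rangle=K\langle|Z_\tau|^2\rangle+O(1)$. Lemmas 1 and 4 now give

$$\frac{\langle\mathcal N_\tau\rangle}N=\frac{TK}N\langle|Z_\tau|^2\rangle+o(1)\longrightarrow q\exp\Bigl(-\frac{\tau st}{2q}\Bigr).$$

If $q\le0$, monotonicity and (27) give $\limsup K/L\le0$. For $\mu\ge-m^2$, Lemmas 1 and 2 show that $\beta\langle\mathcal N_\tau\rangle\le\langle|\phi_m|^2\rangle+o(1)=o(L)$.

For $\mu<-m^2$, we use the Feynman–Kac representation [23]. Since $v\ge0$, the kernel of the one-particle density matrix is nonnegative and is bounded pointwise by that of the ideal gas with the same $\mu$. Every momentum therefore has mean occupation at most $(e^{-\beta\mu}-1)^{-1}\le T/m^2$. There are $O(m^2)$ momenta in $\mathcal N_\tau$, so $\langle\mathcal N_\tau\rangle=O(T)=o(N)$. This proves (3), and with it (4). ∎

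## Appendix

**An infrared bound for nonlinear observables.** The following lemma is a relative of the sum-rule form of the infrared bound [24] and of the spectral monotonicity used in [25]. Its point is that it keeps the sharp constant for nonlinear functions of the field.

Let $K\asymp L$. Let $\Phi:\mathbb C^{J+1}\to\mathbb R$ be a fixed smooth function, bounded together with its first and second derivatives. Let $\mathsf S_j'$ be the multiplier $(1-|p_2|/P_j)_+$, where $1\le P_j\le m$. Put $U_j'=\mathsf S_j'\phi/\sqrt K$ and $\theta'=\Phi(U_0',\dots,U_J')$, and define

$$\Gamma(p_2)^2=\sum_{f=\cos p_2x_2,\ \sin p_2x_2}\Bigl\langle\int\Bigl|\sum_j\mathsf S_j'(f\,\nabla_j\Phi)\Bigr|^2dx_2\Bigr\rangle.$$

The integral is taken over the column $x_1=0$.

**Lemma 5.** *For fixed $p_2$ and $p_1\ne0$, the quantity $1/G_{\theta'}(p)$ is the restriction of a nonnegative concave function of $\omega_1(p_1)$, unless $G_{\theta'}$ vanishes for all such $p_1$. Uniformly in $p_2$ and $0<|p_1|\le N$,*

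$$\omega_1(p_1)G_{\theta'}(p)\le\frac{\Gamma(p_2)^2+o(1)}{2K}.\tag{28}$$

*Proof.* Let $\phi^j\in\mathbb C^{1/a}$ be the $j$th column of the field. We use the Euclidean norm and the real scalar product for columns. Then

$$S=\sum_j\bigl(|\phi^{j+1}-\phi^j|^2+S_0(\phi^j)\bigr),\qquad S_0(\psi)=\sum_i\bigl(|\psi_{i+1}-\psi_i|^2+a^2u(|\psi_i|^2)\bigr).$$

The transfer operator has the kernel $\exp(-\frac12S_0(\psi)-|\psi-\psi'|^2-\frac12S_0(\psi'))$. It is positive definite, with eigenvalues $t_i>0$ and real eigenfunctions.

The quantity $\mathcal O^j=\int e^{-ip_2x_2}\theta'(ja,x_2)\,dx_2$ depends only on $\phi^j$. Expanding in eigenfunctions and summing a geometric series, we obtain, for $p_1\ne0$,

$$G_{\theta'}(p)=\frac{a}{2\sum_it_i^{1/a}}\sum_{i,k}|\mathcal O_{ik}|^2\,\frac{(t_i^{1/a}-t_k^{1/a})(t_i^2-t_k^2)}{(t_i-t_k)^2+t_it_ka^2\omega_1(p_1)}.$$

This has the form $\sum_lw_l/(\omega_1+y_l)$ with $w_l,y_l\ge0$. The reciprocal of such a sum is concave in $\omega_1$, and its product with $\omega_1$ is increasing. All but a fraction $o(1)$ of the $1/a$ momenta $p_1$ exceed $N$ in modulus. Hence, for $0<|p_1|\le N$,

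$$\|\mathcal O^1-\mathcal O^0\|_2^2=a^2\sum_k\omega_1(k)G_{\theta'}(k,p_2)\ge a(1-o(1))\,\omega_1(p_1)G_{\theta'}(p).\tag{29}$$

Let $\Pi$ be the projection on the vertical frequencies $|p_2|\le m$. Applying (6) to each of these $O(m)$ modes, we get

$$\bigl\||\Pi(\phi^{j+l}-\phi^j)|\bigr\|_4^2\le Cml.\tag{30}$$

Consider the real or imaginary part of $\mathcal O^0$. Its Euclidean gradient is $\sqrt{a/K}\,\mathsf e$, where $\mathsf e=\mathsf e(\phi^0)$ is bounded and $\Pi\mathsf e=\mathsf e$. The two values of $\langle|\mathsf e|^2\rangle$ add up to $\Gamma(p_2)^2$. By Taylor's formula and (30), the corresponding part of $\mathcal O^1-\mathcal O^0$ equals $\sqrt{a/K}\;\mathsf e\cdot(\phi^1-\phi^0)$, up to an $L^2$ error $O(am/K)=o(\sqrt{a/K})$. In view of (29), it remains to prove that

$$\|\mathsf e\cdot(\phi^1-\phi^0)\|_2^2\le\tfrac12\langle|\mathsf e|^2\rangle+o(1).\tag{31}$$

Take $l=N^2$ and

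$$X=\sum_{j=1}^l\Bigl(1-\frac{j-1}l\Bigr)\mathsf e\cdot\nabla_{\phi^j}.$$

The coefficients depend only on $\phi^0$, which is not differentiated. Integration by parts therefore gives $\langle(XS)^2\rangle=\langle X^2S\rangle$. We have

$$XS=2\mathsf e\cdot(\phi^1-\phi^0)-\frac2l\,\mathsf e\cdot(\phi^{l+1}-\phi^1)+X\sum_jS_0(\phi^j).$$

By (30), the second term has $L^2$ norm $O(\sqrt{m/l})$. The vertical second difference of $\mathsf e$ has norm $O(a^2m^2)$. Together with (8), this bounds the $L^2$ norm of the third term by $O(lNa^{3/2})$. Both bounds tend to zero. The same estimates give

$$\langle X^2S\rangle=2(1+l^{-1})\langle|\mathsf e|^2\rangle+O(lNa)=2\langle|\mathsf e|^2\rangle+o(1).$$

This proves (31), and hence (28). ∎
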